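\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage{lmodern,microtype,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
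\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{Hilbert irreducibility and fundamental groups of arithmetic schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the whole \'etale fundamental group of a normal arithmetic scheme, surjective over a ring of integers, is generated by a single integral point. It is therefore the Galois group of an unramified extension of a number field. The main tool is a version of Hilbert's irreducibility theorem for infinite extensions of $\Q(t)$ with bounded ramification, which requires no hypothesis on the Galois group. As an application, for each prime $\ell\geq5$ we construct one number field over which simple classical groups in characteristic $\ell$ of unbounded rank are Galois groups of everywhere unramified extensions.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

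Let $F$ be a number field. By an \emph{arithmetic scheme} we mean a normal, faithfully flat $\OO_F$-scheme $\X$ of finite type such that $\X_F$ is geometrically connected. An integral point $x\in\X(\OO_K)$ over a finite extension $K/F$ gives a homomorphism
\[
x_*\colon\pi_1(\OO_K)=\Gal(K^\nr/K)\longrightarrow\pi_1(\X).
\]
For surfaces, Bost--Charles \cite{BC} showed that the image has finite index under a positivity condition on the normal bundle of $x$. Some condition is needed: Chenal \cite{Che} and Keller--Pagano \cite{KP} found surfaces over $\Z$ with a section and with infinite fundamental group. Steklov \cite{Ste} studied the subgroups of $\pi_1(\X)$ that are invisible on the base, and proved that the geometric one shares with $\pi_1(\OO_F)$ the property of being FAb, that is, all its open subgroups have finite abelianization.

This leaves the basic Lefschetz question: is $\pi_1(\X)$ always accounted for by \emph{some} ring of integers? We show that it is, in every dimension and with index one.

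\begin{theoremA}[See Theorem \ref{thm:lefschetz}]
Let $\X/\OO_F$ be an arithmetic scheme. There are a finite extension $K/F$ and a point $x\in\X(\OO_K)$ such that
\[
x_*\colon\pi_1(\OO_K)\longrightarrow\pi_1(\X)
\]
is surjective. Such points are Zariski dense in $\X$.
\end{theoremA}

Every property of the groups $\pi_1(\OO_K)$ that passes to quotients thus holds for $\pi_1(\X)$. For instance, Schmidt's theorem \cite[Corollary 3.3]{Sch} that $\pi_1(\X)$ is FAb reduces to the finiteness of class numbers.

\subsection{Infinite specialization}

For a single finite quotient of $\pi_1(\X)$, Theorem A is a statement of Hilbert irreducibility type. The usual passage to an infinite Galois group \cite[\S10.6]{Ser} requires an open Frattini subgroup, so that only finitely many maximal subgroups have to be avoided. This can fail for $\pi_1(\X)$, as Theorem C below shows. We replace the condition on the group by a condition on the ramification.

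For a finite extension $L/\Q(t)$ let $B_L$ be the integral closure of $\Z[t]$ in $L$, and let $\partial=d/dt$. Let $0\neq\Delta\in\Z[t]$. We say that an algebraic extension $\Omega/\Q(t)$ has \emph{ramification bounded by $\Delta$} if, for every finite subextension $L$,
\[
B_L[1/\Delta]\text{ is \'etale over }\Z[t,1/\Delta]
\qquad\text{and}\qquad
\Delta\cdot\partial B_L\subset B_L.
\]
Examples are the extensions that are ramified at only finitely many height one primes of $\Z[t]$, and tamely so; see Lemma \ref{lem:criterion}. An algebraic number $\alpha$ is \emph{inert} in $\Omega$ if $B_L\otimes_{\Z[t]}\Q(\alpha)$ is a field for every finite subextension $L$.

\begin{theoremB}[See Theorem \ref{thm:hilbert}]
Let $0\neq\Delta\in\Z[t]$. The following numbers are inert in all extensions of $\Q(t)$ with ramification bounded by $\Delta$.
\begin{enumerate}
\item The numbers $a+q^{1/m}$, where $a\in\Z$ with $\Delta(a)\neq0$, where $m\geq4\deg\Delta+3$, and where $q\geq q_0(\Delta,a,m)$ is prime.
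\item The integers $\alpha$ with $|\alpha|\geq\alpha_0(\Delta)$ for which the powerful part of $\Delta(\alpha)$ is at most $|\alpha|^{1/5}$.
\end{enumerate}
\end{theoremB}

The point is that $q_0$ and $\alpha_0$ do not depend on the extension, not even on its degree. If the roots of $\Delta$ are simple and rational, the integers in (2) have density one.

Theorem B turns geometric monodromy groups into Galois groups over a fixed number field. Applied to Jacobians in a Golod--Shafarevich tower of curves, it produces infinite unramified extensions that are very far from class field towers.

\begin{theoremC}[See Theorem \ref{thm:simple}]
Let $\ell\geq5$ be a prime. There is a number field $K$ admitting everywhere unramified Galois extensions whose groups are finite simple classical groups in characteristic $\ell$ of arbitrarily large rank.
\end{theoremC}

Let us indicate why Theorem B holds. If $\alpha=q^{1/m}$ is not inert in $L$, there is a point $y$ above $\alpha$ of small degree. Near the prime $q$, the closure of $y$ in $\spec(B_L)$ has the equation $t^m-q$. The leading Taylor coefficient of a function vanishing to order $j$ at $y$ is therefore divisible, at $q$, by $\alpha^{(m-1)j}$. Bounded ramification limits the denominators at the other primes, uniformly in $L$. For large $m$ the gain exceeds the loss, and there are fewer possible Taylor series than there are functions in $B_L$.

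\subsection{Related work}

The principle that a curve with positive normal bundle carries a subgroup of bounded index is due to Nori \cite{Nor}. Arithmetic versions are due to Bost \cite{Bos}, Calegari--Dimitrov--Tang \cite{CDT} and Bost--Charles \cite{BC}. Proposition \ref{prop:count} is an elementary inequality of this kind, proved by the counting method of Perelli--Zannier \cite{PZ}. In those works positivity is a hypothesis, verified on special surfaces such as modular curves. Our observation is that ramification of $K/\Q$ creates positivity on \emph{every} arithmetic scheme, and enough of it to bring the bound for the index below $2$.

Explicit specializations that preserve irreducibility go back to Sprind\v{z}uk \cite{Spr}, with thresholds depending on the cover. Unramified extensions with a given simple group are usually obtained by specialization and Abhyankar's lemma, over a base field depending on the group; see \cite{KNS} and its references. The tower in Section \ref{sec:tower} is a variant of those of \cite{Che,KP}, arranged to be totally degenerate at two primes.

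\subsection*{Notation}
We write $\Gal_k$ for the absolute Galois group of a field $k$, and $\pi_1(R)$ for $\pi_1(\spec R)$. For a number field $K$, the field $K^\nr$ is the maximal extension unramified at the finite places. For a complete discretely valued field $k$, it is the maximal unramified extension; unramified extensions have separable residue extensions by definition. The \textbf{powerful part} of an integer $n\neq0$ is the product of the $p^{v_p(n)}$ with $v_p(n)\geq2$.

\section{Hilbert irreducibility}

\subsection{Bounded ramification}

Let $k_p$ be the completion of $\Q(t)$ for the $p$-adic Gauss absolute value. An extension of this absolute value to an algebraic extension of $\Q(t)$ is called a \textbf{Gauss place}. The derivation $\partial$ extends continuously to $k_p$, and then uniquely to $\bar k_p$.

\begin{defi}
An algebraic extension $\Omega/\Q(t)$ is \textbf{moderate at $p$} if there are a finite extension $k'/k_p$ and an integer $e\geq0$ such that every $\Q(t)$-embedding $\Omega\to\bar k_p$ has image in
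\[
k'^{\,\nr}\bigl(f^{1/n}: f\in k'^{\,\nr},\ v_p(n)\leq e\bigr).
\]
\end{defi}

\begin{lem}\label{lem:criterion}
Suppose that $\Omega/\Q(t)$ is unramified at all but finitely many height one primes of $\Z[t]$, and is moderate at every $p$. Then $\Omega$ has ramification bounded by some $\Delta$. The roots of $\Delta$ can be taken to be simple and equal to the finite branch points of $\Omega$.
\end{lem}

\begin{proof}
Step 1: For each $p$ there is $r'>0$ with $|\partial f|\leq|f|/r'$ for all $f\in\Omega$ and all Gauss places above $p$.

We use Dwork's generic Taylor expansion $T(f)=\sum_j(\partial^jf/j!)h^j$, which is a ring homomorphism on $\bar k_p$. Let $k(r)$ be the ring of those $f$ for which $T(f)$ converges on the closed disc of radius $r$. Since $\OO_{k'}$ is finite over $\OO_{k_p}$, it is stable under $c\partial$ for some power $c$ of $p$. Derivations extend along \'etale maps, so $c\partial$ also preserves the valuation ring of $k'^{\,\nr}$. As $|j!|\geq|p|^j$, we obtain $k'^{\,\nr}\subset k(r)$ for $r\leq|cp^2|$.

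For such $r$ the ring $k(r)$ is algebraic over $k_p$, hence a field. If $0\neq f\in k(r)$, then $T(f)$ is a unit in the Tate algebra of radius $r$. Thus $T(f)=f(1+u)$ with $u(0)=0$ and $\|u\|_r<1$. In particular $|\partial f|\leq|f|/r$.

Put $r'=r|p|^{e+2}$. Then $\|u\|_{r'}\leq|p|^{e+2}$, so the binomial series $(1+u)^{1/n}$ converges on the disc of radius $r'$ whenever $v_p(n)\leq e$. Hence $f^{1/n}\in k(r')$. Every image of $\Omega$ therefore lies in $k(r')$, and the preceding paragraph, applied to $r'$, gives the claim.

Step 2: Let $\Delta_0$ be a product of generators of the ramified height one primes, and let $L\subset\Omega$ be finite over $\Q(t)$. By purity of the branch locus, $B_L[1/\Delta_0]$ is \'etale over $\Z[t,1/\Delta_0]$. Since $B_L$ is normal, stability under a derivation can be tested at its height one primes. At those not containing $\Delta_0$, the local ring is stable under $\partial$. At those of residue characteristic zero, it is stable under $\Delta_0\partial$. The remaining ones lie above finitely many primes $p$. By Step 1 they are stable under $N\partial$ for an integer $N\geq1$ independent of $L$. Take $\Delta=N\Delta_0$.
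\end{proof}

\subsection{Taylor coefficients}

In this subsection $L/\Q(t)$ has finite degree $D$ and ramification bounded by $\Delta$, and $B=B_L$. We fix a number field $K$ of degree $n$ and a ring homomorphism $y\colon B\to\OO_K$ such that $\alpha=y(t)$ satisfies $\Delta(\alpha)\neq0$. As $L$ is unramified at $y$, Taylor expansion is an injective ring homomorphism
\[
\tau\colon B\longrightarrow K[[h]],\qquad
\tau(f)=\sum_{j\geq0}c_j(f)h^j,\qquad c_j(f)=y(\partial^jf)/j!,
\]
with $\tau(t)=\alpha+h$. Let $\Phi\in\Z[t]$ be the minimal polynomial of $\alpha$.

\begin{lem}\label{lem:local}
Let $v$ be a finite place of $K$, let $\m\subset B$ be the preimage of its prime ideal, and let $f\in B$.
\begin{enumerate}
\item If $|\Delta(\alpha)|_v=1$, then $|c_j(f)|_v\leq1$.
\item In general, $|c_j(f)|_v\leq|j!\,\Delta(\alpha)^j|_v^{-1}$.
\item If $B_\m/(\Phi)$ is a domain and $c_i(f)=0$ for $i<j$, then $|c_j(f)|_v\leq|\Phi'(\alpha)|_v^j$.
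\end{enumerate}
\end{lem}

\begin{proof}
(1) By \'etaleness, $y$ lifts uniquely to a map $B[1/\Delta]\to\OO_{K,v}[[h]]$ with $t\mapsto\alpha+h$. This lift is $\tau$.

(2) The identity $\partial(g/\Delta^j)=(\Delta\partial g-j\Delta'g)/\Delta^{j+1}$ shows inductively that $\Delta^j\partial^jf\in B$.

(3) The kernel of $y\colon B_\m\to\OO_{K,v}$ has height one and contains the nonzero prime ideal $(\Phi)$, so it equals $(\Phi)$. If $f\neq0$, write $f=\Phi^iu$ with $u\in B_\m$ and $y(u)\neq0$. The leading term of $\tau(f)$ is then $\Phi'(\alpha)^iy(u)h^i$, and $|y(u)|_v\leq1$.
\end{proof}

\begin{prop}\label{prop:count}
Let $R>1$, $\rho>0$ and $\gamma\in K^\times$ satisfy the following conditions.
\begin{itemize}
\item For every $\sigma\colon K\to\C$ we have $|\sigma\alpha|\leq R$, and $\Delta$ has no zero in the disc $|t-\sigma\alpha|\leq\rho$.
\item If $f\in B$ and $c_i(f)=0$ for $i<j$, then $c_j(f)\in\gamma^j\OO_K$.
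\end{itemize}
Put $\lambda=\rho\min_\sigma|\sigma\gamma|$ and assume that $\lambda>1$. Then
\[
\frac nD\geq\frac{\log R\cdot\log\lambda}{(\log(R+\rho))^2}.
\]
\end{prop}

\begin{proof}
Choose $f_1,\dots,f_D\in B$ linearly independent over $\Q(t)$. For an integer $E\geq1$, let $\mathcal F$ be the set of elements
\[
f=\sum_{i=1}^D\sum_{e=0}^Ea_{ie}t^ef_i,\qquad a_{ie}\in\Z,\quad0\leq a_{ie}\leq R^{E-e}.
\]
Then $\log\#\mathcal F\geq\frac12DE^2\log R$.

The cover defined by $B\otimes\C$ is \'etale, hence split, over a slightly larger disc than $|t-\sigma\alpha|\leq\rho$. So each series $\sigma\tau(f_i)$ is holomorphic on $|h|\leq\rho$. Cauchy's inequality gives, for $f\in\mathcal F$,
\[
|\sigma c_j(f)|\leq S\rho^{-j},\qquad S=C(E+1)(R+\rho)^E,
\]
where $C\geq1$ depends on the $f_i$ but not on $E$.

Consider the elements of $\mathcal F$ with prescribed $c_0,\dots,c_{j-1}$. Their coefficients $c_j$ lie in one coset of $\gamma^j\OO_K$. Give $K\otimes\mathbb R$ the norm $\max_\sigma|\sigma(\cdot)|$. A nonzero algebraic integer has norm at least $1$ in this sense, so distinct elements of the coset have distance at least $(\lambda/\rho)^j$. Comparing volumes of balls, we find at most $(1+2S/\lambda^j)^n$ possible values of $c_j$. If $\lambda^j>2S$, there is at most one. Since $\tau$ is injective,
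\[
\log\#\mathcal F\leq n\sum_{j\geq0,\ \lambda^j\leq2S}\log\frac{4S}{\lambda^j}
=\frac{n(\log S)^2}{2\log\lambda}+O(\log S).
\]
Divide both estimates by $E^2$ and let $E\to\infty$.
\end{proof}

\subsection{Inert points}

\begin{thm}\label{thm:hilbert}
Let $0\neq\Delta\in\Z[t]$ have degree $d$, and let $\Omega/\Q(t)$ have ramification bounded by $\Delta$.
\begin{enumerate}
\item Let $a\in\Z$ with $\Delta(a)\neq0$, and let $m\geq4d+3$. Then $a+q^{1/m}$ is inert in $\Omega$ for all primes $q\geq q_0(\Delta,a,m)$.
\item Let $\alpha\in\Z$ with $|\alpha|\geq\alpha_0(\Delta)$, and suppose that the powerful part of $\Delta(\alpha)$ is at most $|\alpha|^{1/5}$. Then $\alpha$ is inert in $\Omega$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\alpha$ be the number in question and $m$ its degree, so that $m=1$ in (2). We may assume $\Delta(\alpha)\neq0$. Let $L\subset\Omega$ have degree $D$ over $\Q(t)$. Then $B_L\otimes_{\Z[t]}\Q(\alpha)$ is an \'etale $\Q$-algebra of dimension $mD$. Let $K$ be any of its factors, $n=[K:\Q]$, and let $y\colon B=B_L\to\OO_K$ be the projection. It suffices to show that $n>mD/2$. Below, $f\in B$ satisfies $c_i(f)=0$ for $i<j$, and $v$ is a place of $K$ above a prime $p$.

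(1) After translating $t$ we may assume $a=0$. Let $q\nmid m\Delta(0)$. We claim that the second condition of Proposition \ref{prop:count} holds with
\[
\gamma=\frac{\alpha^{m-1}}{m\Delta(\alpha)^2}.
\]

Suppose that $p=q$. Then $m\Delta(\alpha)$ is a unit at $v$. Hence $B_\m/(t^m-q)$ is a local ring, essentially \'etale over the discrete valuation ring $\Z[\alpha]_{(\alpha)}$. It is therefore a discrete valuation ring, and Lemma \ref{lem:local}(3) gives
\[
|c_j(f)|_v\leq|m\alpha^{m-1}|_v^j=|\gamma|_v^j.
\]

Suppose that $p\neq q$, so that $\alpha$ is a unit at $v$. If $\Delta(\alpha)$ is a unit too, we use Lemma \ref{lem:local}(1). Otherwise $|m\Delta(\alpha)|_v\leq|p|_v$, because either $p\mid m$ or $p$ is unramified in $\Q(\alpha)$. Then $|j!|_v\geq|m\Delta(\alpha)|_v^j$, and Lemma \ref{lem:local}(2) gives $|c_j(f)|_v\leq|\gamma|_v^j$. This proves the claim.

For large $q$ the first condition holds with $R=q^{1/m}$ and $\rho=1$. Moreover $\lambda\geq cR^{m-1-2d}$ with $c=c(\Delta,m)>0$. Proposition \ref{prop:count} yields
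\[
n/D\geq m-1-2d-o(1)\geq(m+1)/2-o(1)
\]
as $q\to\infty$. The error term depends only on $\Delta$, $m$ and $q$, which proves (1).

(2) Let $N$ be the content of $\Delta$. Let $P$ be the product of the $p^{v_p(\Delta(\alpha))}$ over the primes with $p\mid N$ or $p^2\mid\Delta(\alpha)$. Then $P\leq N|\alpha|^{1/5}$. We claim that $\gamma=P^{-2}$ is admissible. This follows from Lemma \ref{lem:local}(1) if $p\nmid\Delta(\alpha)$, and from Lemma \ref{lem:local}(2) if $p\mid P$.

For the remaining primes, $v_p(\Delta(\alpha))=1$ and $p\nmid N$. Then $\Delta$ and $t-\alpha$ are regular parameters of $A=\Z[t]_{(p,t-\alpha)}$, and the generic point of the divisor $\Delta=0$ has characteristic zero. By Abhyankar's lemma \cite[Expos\'e XIII, \S5]{SGA1}, the strict henselization of $B_\m$ is $A^{\mathrm{sh}}[\Delta^{1/e}]$ for some $e$. Its quotient by $t-\alpha$ is defined by an Eisenstein polynomial over $\Z_{(p)}^{\mathrm{sh}}$. Hence $B_\m/(t-\alpha)$ is a discrete valuation ring, and $|c_j(f)|_v\leq1$ by Lemma \ref{lem:local}(3).

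For large $|\alpha|$ we may take $R=|\alpha|$ and $\rho=R/2$. Then $\lambda\geq R^{3/5}/(2N^2)$. Thus $n/D\geq3/5-o(1)$, with an error depending only on $\Delta$ and $|\alpha|$.
\end{proof}

\begin{rem}\label{rem:specialize}
Suppose that $\Omega$ is Galois over a finite subextension $L_0$, and that $\alpha$ is inert in $\Omega$. Then $L_0$ has a unique place $z$ above $\alpha$. It is unramified in $\Omega$, and its decomposition group is all of $\Gal(\Omega/L_0)$. Thus specialization at $z$ preserves the Galois group.
\end{rem}

\section{\'Etale fundamental groups}

\subsection{Curves with many integral points}

Let $\X/\OO_F$ be an arithmetic scheme. By the theorem of Rumely and Moret-Bailly \cite[Th\'eor\`eme 0.7]{MB}, we have $\X(\OO_E)\neq\emptyset$ for some finite extension $E/F$. We spread one such point out to a family.

\begin{lem}\label{lem:curve}
Assume $\dim\X_F\geq1$, and let $U\subset\X_F$ be a dense open. There are a smooth geometrically connected curve $C\subset U$, with completion $\overline C$, and a nonconstant $t\in F(C)$ having a pole at each point of $\overline C\setminus C$, such that:
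\begin{enumerate}
\item the map $\pi_1(C)\to\pi_1(\X)$ is surjective;
\item every Gauss place of $F(C)/\Q(t)$ has a center on $\X$;
\item if $z\in C$ is a closed point with residue field $K$ and $t(z)\in\OO_K$, then $z$ extends to a point of $\X(\OO_K)$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $U$ is smooth and affine. Removing the closure of $\X_F\setminus U$ from $\X$ leaves a scheme that is still surjective over $\OO_F$, for dimension reasons. So some closed point $z_0\in U$ underlies an integral point of $\X$.

Take a smooth projective compactification of $U$ with strict normal crossings boundary. Let $C$ be the part in $U$ of a general complete intersection curve of large multidegree through $z_0$. By the Lefschetz theorem for such curves (see \cite{EK}), the map $\pi_1(C)\to\pi_1(U)$ is surjective. Since $\X$ is normal, (1) follows.

By Riemann--Roch there is a nonconstant $t_0\in F(C)$ whose only zero is $z_0$ and which has a pole at each point of $\overline C\setminus C$. Let $A$ be the integral closure of $\Z[t_0]$ in $F(C)$. The morphism $\spec(A\otimes\Q)\subset C\to\X$ extends to $\spec(A[1/N])$ for some $N\geq1$. We take $t=t_0/M$, where $M$ is a power of $N$. Then (2), and the local version of (3), hold at all primes not dividing $N$.

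Let $p\mid N$, and let $\overline C{}^{\an}$ be the Berkovich space of $\overline C\otimes_\Q\Q_p$. Let $V\subset C^\an$ be the set of points whose valuation has a center on $\X$. We claim that $V$ is a neighborhood of each point $\xi$ above $z_0$. Choose an affine open $\spec\Z[\varphi_1,\dots,\varphi_r]\subset\X$ containing a center of $\xi$. Each $\varphi_i(\xi)$ is a root of a monic polynomial $P_i$ over $\Z_p$. The open conditions $|P_i(\varphi_i)|<1$ imply $|\varphi_i|\leq1$, which proves the claim.

By compactness, $V$ contains $\{|t_0|\leq\varepsilon\}$ for some $\varepsilon>0$. If $M$ is large, then $V$ contains $\{|t|\leq1\}$ for every $p\mid N$. This proves (2). It also shows that the point $z$ in (3) extends over each local ring of $\OO_K$. As $z$ extends over a dense open of $\spec(\OO_K)$, we obtain (3) by gluing.
\end{proof}

\subsection{Generation by one point}

\begin{thm}\label{thm:lefschetz}
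Let $\X/\OO_F$ be an arithmetic scheme and $U\subset\X_F$ a dense open. There are infinitely many finite extensions $K/F$ of the same degree, each with a point $x\in\X(\OO_K)$, such that $x_K\in U(K)$ and $x_*\colon\pi_1(\OO_K)\to\pi_1(\X)$ is surjective.
\end{thm}

\begin{proof}
Replacing $\X$ by $\mathbb A^1_\X$ if necessary, we may assume $\dim\X_F\geq1$. Take $C$ and $t$ from Lemma \ref{lem:curve}. The surjection $\pi_1(C)\to\pi_1(\X)$ defines a Galois extension $\Omega/F(C)$ with group $\pi_1(\X)$.

This extension is unramified at the closed points of $C$. It is also unramified at all Gauss places, because they have centers on $\X$. Hence $\Omega/\Q(t)$ and the finite extension $F(C)/\Q(t)$ ramify at the same height one primes of $\Z[t]$. Moreover $\Omega$ is moderate at every $p$: take for $k'$ the compositum of $k_p$ and all images of $F(C)$ in $\bar k_p$. By Lemma \ref{lem:criterion}, $\Omega$ has bounded ramification.

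Let $\alpha=a+q^{1/m}$ be as in Theorem \ref{thm:hilbert}(1). Let $z\in C$ be the point above $\alpha$, and $K$ its residue field. By Remark \ref{rem:specialize}, the map $\Gal_K\to\pi_1(\X)$ is surjective. Since $\alpha$ is an algebraic integer, $z$ extends to $x\in\X(\OO_K)$, and the surjection factors through $x_*$. Finally $[K:\Q]=m[F(C):\Q(t)]$ and $q$ ramifies in $K$, so varying $q$ gives infinitely many fields.
\end{proof}

\begin{rem}
Surjectivity of $\X\to\spec(\OO_F)$ is what bounds the wild ramification. If $\X$ is only defined over $\OO_F[1/N]$, our argument does not decide whether the Galois group of one algebraic point surjects onto all of $\pi_1(\X)$.
\end{rem}

\section{Unramified extensions with simple Galois groups}

We fix a prime $\ell\geq5$. Over a complete algebraically closed non-archimedean field, a smooth projective curve is a \textbf{Mumford curve} if its analytification is locally isomorphic to open subsets of $\PP^1$. Equivalently, all components of its semistable reduction are rational. Its finite topological covers are then the generic fibers of the finite \'etale covers of a semistable model, and correspond to the finite covers of the dual graph. See \cite{FvdP} for these facts and for the uniformization of the Jacobian.

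\subsection{A tower of curves}\label{sec:tower}

\begin{prop}\label{prop:tower}
There are a finite set $\Sigma\subset\Z$, a number field $F$ and a tower
\[
\cdots\longrightarrow Y_1\longrightarrow Y_0\longrightarrow\PP^1_F
\]
of smooth projective geometrically connected curves with the following properties.
\begin{enumerate}
\item Each $Y_i\to\PP^1_F$ is Galois with a $2$-group $G_i$, is unramified outside $\Sigma$, and has ramification index $2$ over $\Sigma$. The irreducible representations of the $G_i$ over $\overline\F_\ell$ have unbounded dimension.
\item The curve $Y_0$ has a stable model $\Y_0/\OO_F$, and each $Y_i\to Y_0$ extends to a finite \'etale cover $\Y_i\to\Y_0$. Some $y_0\in Y_0(F)$ splits completely in every $Y_i$.
\item For each embedding $F\to\C_\ell$, the curve $Y_0$ becomes a Mumford curve.
\end{enumerate}
\end{prop}

\begin{proof}
Step 1: A hyperelliptic curve. Let $k$ be a large integer. Let $A$ be a power of $2$ with $6k<A/4\leq12k$, and $B$ a power of $\ell$ with $6k<B\leq6\ell k$. Choose integers $a_1,\dots,a_k\in[0,6k]$ such that the $2k$ numbers $a_i,a_i+B$ are distinct modulo $A/4$, and the $2k$ numbers $a_i,a_i+A$ are distinct modulo $B$. This can be done successively, since each choice excludes at most six values. Put
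\[
f_i=(x-a_i)(x-a_i-A)(x-a_i-B)(x-a_i-A-B).
\]
Let $\Sigma$ be the set of the $4k$ roots of the $f_i$. Let $H/\Q$ be the curve $y^2=\prod f_i$, of genus $g=2k-1$. It has good reduction outside the set $S$ of primes at most $(54+6\ell)k$, and $\#S=O(k/\log k)$.

Over $\C_2$, divide $\Sigma$ into the pairs $\{b,b+A\}$ with $b\in\{a_i,a_i+B\}$. The discs $|x-b|\leq|A/4|$ are disjoint, and $(x-b)(x-b-A)$ is a square outside the disc around $b$. Over $\C_\ell$, the same holds for the pairs $\{b,b+B\}$ with $b\in\{a_i,a_i+A\}$ and the discs $|x-b|\leq|B|$. In both cases $H^\an$ is locally isomorphic to a conic, so $H$ is a Mumford curve. Moreover each $f_i$ is locally a square on $H^\an$, so the \'etale double cover of $H$ defined by $\sqrt{f_i}$ is topological.

Step 2: An infinite group. Let $\Pi$ be the pro-$2$ completion of $\pi_1(H_{\overline\Q},w_0)$, where $w_0$ is a Weierstrass point. It has $2g$ generators and one relation. The action of $\Gal_\Q$ on $\Pi$ is trivial on the Frattini quotient and unramified at the primes outside $S$. It therefore factors through a pro-$2$ group with at most $\#S+1$ generators.

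For $p\in S$, choose a place of $\overline\Q$ above $p$. Let $N_p$ be the kernel of the specialization map from $\Pi$ onto the pro-$2$ fundamental group of the geometric stable reduction. For $p=2,\ell$ the target is free of rank $g$, so $N_p$ is normally generated by $g$ elements. For odd $p$, it is normally generated by at most $3g$ vanishing cycles, one for each node.

Let $G$ be the quotient of the coinvariants $\Pi_{\Gal_\Q}$ by the closed normal subgroup generated by $N_2$, by $N_\ell$, and by the squares of the vanishing cycles at the other primes of $S$. It has a presentation with at most
\[
1+2g(\#S+1)+2g+3g\#S=O(k^2/\log k)
\]
relations. By Step 1 the characters defined by the $\sqrt{f_i}$ factor through $G$, and they span a space of dimension $k-1$. By the Golod--Shafarevich theorem, a finite $2$-group of generator rank $d\geq1$ needs more than $d^2/4$ relations. So $G$ is infinite for large $k$.

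Step 3: The tower. The hyperelliptic involution $\iota$ fixes $w_0$ and preserves the kernel of $\Pi\to G$. Choose open subgroups $U_0\supset U_1\supset\cdots$ of $G$ with trivial intersection, normal in $G\rtimes\langle\iota\rangle$. We arrange that $U_0$ contains no nontrivial image of one of the chosen vanishing cycles. As $\Gal_\Q$ acts trivially on $G$, the $U_i$ define covers $Y_i\to H$ over $\Q$ in which $w_0$ splits completely. They are Galois over $\PP^1$, with group $G_i=(G/U_i)\rtimes\langle\iota\rangle$. Let $y_0\in Y_0$ lie above $w_0$, and let $F$ be a field over which $Y_0$ has stable reduction.

Over $\overline\Q_p$, the cover $Y_i\to Y_0$ extends to an \'etale cover of stable models. For $p\notin S$ this is Grothendieck's specialization theorem. For $p=2,\ell$ it holds because $N_p$ maps trivially to $G$, which also gives (3). For the other $p\in S$, the covers of $H$ extend to tame admissible covers of its stable model. The inertia groups at the nodes have order at most $2$ in $G$ and meet $U_0$ trivially, so $Y_i\to Y_0$ is \'etale at the nodes as well.

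These \'etale covers descend to the strict henselizations of $\OO_F$, with split fiber over $y_0$. A Galois cover split at $y_0$ is determined by its geometric base change. Hence the descended covers have generic fiber $Y_i$, which proves (2).

Finally, $G$ is FAb by \cite[Theorem C(2)]{Ste}, being a quotient of $[\pi_1(H_{\overline\Q},w_0)]_{\Gal_\Q}$. Since it is infinite, it is not solvable. Irreducible representations of $2$-groups over $\overline\F_\ell$ are monomial, so a bound on their dimensions would bound the derived length of the $G_i$. This proves (1).
\end{proof}

\subsection{Torsion in a family of Jacobians}

For an element $s\notin\Sigma$ of a field containing $F$, let $Z_{i,s}$ be the double cover of $Y_i$ defined by $w^2=s-x$, and let $J_{i,s}$ be its Jacobian. The curve $Z_{i,s}=Z_{0,s}\times_{Y_0}Y_i$ is geometrically connected, since the double cover is ramified.

\begin{lem}\label{lem:torsion}
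Let $k\supset F$ be a complete discretely valued field of residue characteristic $p>0$, and let $s\in k\setminus\Sigma$. If $p=\ell$, assume $|s|>1$. There is a finite extension $k'/k$, with uniformizer $\varpi$, such that all points of all $J_{i,s}[\ell]$ are defined over
\[
k'^{\,\nr}(\varpi^{1/\ell})\quad\text{if }p\neq\ell,
\qquad\qquad
k'\bigl(\mu_\ell,(k'^\times)^{1/\ell}\bigr)\quad\text{if }p=\ell.
\]
\end{lem}

\begin{proof}
Choose $k'$ such that $Z_{0,s}$ has a semistable model $\mathcal Z_0$ mapping to $\Y_0$; see \cite{Liu}. Then $\mathcal Z_i=\mathcal Z_0\times_{\Y_0}\Y_i$ is \'etale over $\mathcal Z_0$, and is thus a semistable model of $Z_{i,s}$. If $p\neq\ell$, every inertia element $\sigma$ satisfies $(\sigma-1)^2=0$ on $J_{i,s}[\ell]$, by Grothendieck's monodromy theorem. So inertia acts through its tame quotient of order $\ell$.

Let $p=\ell$. Over a complete algebraically closed extension, the cover $w^2=s-x$ splits over $|x|<|s|$. The cover $Y_0\to\PP^1$ splits over the disc $|x|>1$, being \'etale there and Galois of degree prime to $\ell$. These two regions cover $\PP^1$. Hence $Z_{0,s}$ is locally isomorphic to $Y_0$ or to a conic, and is a Mumford curve.

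After enlarging $k'$, we may assume that $\Gal_{k'}$ acts trivially on the dual graph of the geometric special fiber of $\mathcal Z_0$, and that $Z_{0,s}$ has a rational point above $y_0$. The dual graph of $\mathcal Z_i$ is a connected cover of this graph, on which $\Gal_{k'}$ acts by deck transformations. They have a fixed point because $y_0$ splits, so they are trivial. Thus $J_{i,s}$ has split toric reduction over $k'$. It is the analytic quotient of a split torus by a lattice of $k'$-points, and the claim follows.
\end{proof}

Now let $s=t+1/\ell$, and put
\[
\Omega=F(t)\bigl(J_{i,s}[\ell]:i\geq0\bigr),\qquad\mathcal G=\Gal(\Omega/F(t)).
\]

\begin{prop}\label{prop:unramified}
There are a number field $K'$ and a continuous homomorphism $\pi_1(\OO_{K'})\to\mathcal G$ with open image.
\end{prop}

\begin{proof}
For some nonzero $\Delta_0\in\Z[t]$, divisible by $\ell$ and by the discriminant of $F$, the curve $Z_{0,s}$ has a smooth proper model over $\OO_F[t,1/\Delta_0]$ mapping to $\Y_0$. Pulling back the $\Y_i$ gives smooth proper models of all $Z_{i,s}$. So $\Omega/\Q(t)$ is unramified away from $\Delta_0$.

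We have $|s|>1$ at the Gauss places above $\ell$. Lemma \ref{lem:torsion}, applied to the completions of $F(t)$, therefore shows that $\Omega$ is moderate at every $p$. By Lemma \ref{lem:criterion} and Theorem \ref{thm:hilbert}, some algebraic integer $\alpha$ with $\Delta_0(\alpha)\neq0$ is inert in $\Omega$. Let $K_0=F(\alpha)$, and let $K_\infty/K_0$ be generated by all the $J_{i,\alpha+1/\ell}[\ell]$. Then $\Gal(K_\infty/K_0)\simeq\mathcal G$ by Remark \ref{rem:specialize}.

The extension $K_\infty/K_0$ is unramified at the finite places not dividing $\Delta_0(\alpha)$. At each remaining place $v$, we apply Lemma \ref{lem:torsion} to $K_{0,v}$ and $\alpha+1/\ell$. Now $k'$ is a local field, so $k'^\times/(k'^\times)^\ell$ is finite. Hence $K_\infty$ becomes unramified over a finite extension of $K_{0,v}$. By weak approximation and Krasner's lemma, there is a finite Galois extension $K'/K_0$ whose completions contain these finitely many local fields. Then $K'K_\infty/K'$ is unramified at all finite places.
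\end{proof}

\subsection{Simple quotients}

We use the following two results. The first is \cite[\S2.1, Theorems 2.4 and 4.4]{DR}. The identification with cohomology is stated there with complex coefficients; it is a calculation with cocycles which is valid over any field, see also \cite[\S1]{Det}.

\begin{thm}[Katz, Dettweiler--Reiter]\label{thm:MC}
Let $V$ be an irreducible local system of $\overline\F_\ell$-vector spaces of rank at least $2$ on $\C\setminus\Sigma$, with standard monodromy generators $A_1,\dots,A_r$ satisfying $A_1\cdots A_r=1$. Let $\chi_s$ be the quadratic character defined by $\sqrt{s-x}$, and let $j$ be the inclusion of $\C\setminus(\Sigma\cup\{s\})$ in $\PP^1(\C)$. Then the local system
\[
W\colon s\longmapsto\mathrm H^1\bigl(\PP^1(\C),j_*(V\otimes\chi_s)\bigr)
\]
on $\C\setminus\Sigma$ is irreducible. Its stalk is $\bigoplus_{\nu=1}^rV/\ker(A_\nu-1)$. Its $\nu$-th monodromy generator $T_\nu$ acts as $-A_\nu$ on the $\nu$-th summand, and $T_\nu-1$ has image in that summand.
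\end{thm}

A linear automorphism $T$ is called \textbf{quadratic} if $(T-1)^2=0$.

\begin{thm}[Thompson \cite{Tho}; see also \cite{Ho,Tim}]\label{thm:thompson}
Let $\ell\geq5$. A nontrivial finite irreducible linear group over $\F_\ell$ that is generated by quadratic elements is a central product of quasisimple groups, whose simple quotients are of Lie type in characteristic $\ell$.
\end{thm}

The same then holds over $\overline\F_\ell$: realize the group over a finite field and pass to an irreducible $\F_\ell$-constituent, which is faithful.

\begin{thm}\label{thm:simple}
There is a totally imaginary number field $K$ such that $\pi_1(\OO_K)$ surjects onto finite simple classical groups in characteristic $\ell$ of arbitrarily large rank.
\end{thm}

\begin{proof}
Step 1: Geometric monodromy. Let $\Gamma\subset\mathcal G$ be the image of $\Gal_{\overline F(t)}$, a closed normal subgroup, and let $r=\#\Sigma$. Let $V$ be an irreducible representation of some $G_i$ over $\overline\F_\ell$, with $\dim V\geq2$. Since $G_i$ acts on $Z_{i,s}$ over $F(t)$, the group $\mathcal G$ acts on
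\[
W=\Hom_{G_i}\bigl(V^\vee,\mathrm H^1(Z_{i,s}\otimes\overline{F(t)},\overline\F_\ell)^-\bigr),
\]
where the minus sign refers to $w\mapsto-w$. As $\ell\nmid2\#G_i$, the restriction of $W$ to $\Gamma$ is the local system of Theorem \ref{thm:MC}.

We have $A_\nu^2=1$, so $-A_\nu$ is the identity on $V/\ker(A_\nu-1)$. Hence each $T_\nu$ is quadratic. Furthermore $\dim W=\sum\rk(A_\nu-1)\geq\dim V$, because the images of the $A_\nu-1$ span $V$. By Theorem \ref{thm:thompson}, the image of $\Gamma$ is a central product of quasisimple groups $Q_1,\dots,Q_b$. Accordingly $W=W_1\otimes\cdots\otimes W_b$, with $W_\mu$ an irreducible $Q_\mu$-module.

Step 2: Unbounded rank. In odd characteristic, the tensor product of two nontrivial unipotent maps has a Jordan block of size at least $3$. Writing $T_\nu$ as a product of unipotent elements of the $Q_\mu$, we see that it lies in a single factor. Since the $T_\nu$ generate, we have $b\leq r$, and each $Q_\mu$ contains a nontrivial element acting quadratically on $W_\mu$. Choose $\mu$ with
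\[
\dim W_\mu\geq(\dim V)^{1/r},
\]
and let $S_V$ be the simple quotient of $Q_\mu$.

As $\ell\geq5$, the group $Q_\mu$ is a quotient of the simply connected finite group of Lie type attached to $S_V$. By Steinberg's theorem \cite{Stb}, $W_\mu$ is a tensor product of Frobenius twists of restricted irreducible modules. The same remark on Jordan blocks shows that only one factor is nontrivial. A given root system has only finitely many restricted weights, so $\dim W_\mu$ is bounded in terms of $\ell$ and the rank of $S_V$. By Proposition \ref{prop:tower}(1), the ranks of the groups $S_V$ are unbounded. Those of rank greater than $8$ are classical.

Step 3: A common base field. Take $K'$ from Proposition \ref{prop:unramified}; we may assume it is totally imaginary. Let $K''$ be the compositum of the unramified extensions of $K'$ of degree at most $r$. Let $K/K''$ be the maximal unramified Galois extension that is solvable of derived length at most $3$. These are number fields, by Hermite's theorem and class field theory, and they do not depend on $V$.

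The group $\pi_1(\OO_{K'})$ permutes $Q_1,\dots,Q_b$ by conjugation. Since $b\leq r$, the group $\pi_1(\OO_{K''})$ normalizes each of them, and so maps to $\Aut(S_V)$. The group $\Out(S_V)$ is solvable of derived length at most $3$. Hence $\pi_1(\OO_K)$ maps to the group $S_V$ of inner automorphisms.

Let $\mathcal G_K\subset\mathcal G$ be the image of $\pi_1(\OO_K)$, and let $c$ be its index. Conjugation maps $\Gamma$ onto $S_V$, so the image of $\Gamma\cap\mathcal G_K$ has index at most $c$ in $S_V$. A simple group of order greater than $c!$ has no proper subgroup of index at most $c$. Therefore $\pi_1(\OO_K)\to S_V$ is surjective whenever the rank of $S_V$ is large.
\end{proof}

\end{document}
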